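\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[round]{natbib}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{appxlem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inp}[2]{\langle#1,#2\rangle}
\allowdisplaybreaks

\title{A Non-parametric Stein Phenomenon for Bochner Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the empirical estimator of a Hilbert space-valued mean is inadmissible, at a fixed sample size, when the location, scale and shape of the distribution are all unknown. For every $d>2$ and every $n\ge n_0(d)$, one explicit estimator has strictly smaller mean squared error under \emph{every} distribution with finite variance whose covariance operator satisfies $\Tr\Sigma\ge d\norm{\Sigma}$. No symmetry, density, independence of coordinates or higher moment is assumed. The threshold $2$ is sharp. A second, tuning-free estimator dominates for all $n\ge3$ once $d$ exceeds an absolute constant, and it achieves a fraction $1-\mathcal{O}(d^{-1/2})$ of the gain of oracle shrinkage. In the other direction, domination is impossible for $n\le2$. It is also impossible, for every $n$ and $d$, if the empirical estimator is moved straight towards the target, as in \citet{muandet} and \citet{utpala}. The direction of shrinkage has to be corrected for skewness.
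\end{abstract}

\section{Introduction}
Suppose $X_1,\ldots,X_n$ are drawn independently from an unknown distribution $\PP$ on a measurable space $\mathcal{X}$, and $r$ is a measurable map from $\mathcal{X}$ to a separable real Hilbert space $\HH$ with $\E\norm{r(X_1)}^2<\infty$. Mean vectors, multinomial probabilities and kernel mean elements are all Bochner integrals
\[
\mu=\int_{\mathcal{X}}r(x)\,d\PP(x).
\]
The empirical estimator $\hat\mu=\frac1n\sum_i r(X_i)$ has risk $\Delta=\E\norm{\hat\mu-\mu}^2=\frac1n\Tr\Sigma$, where $\Sigma$ is the covariance operator of $r(X_1)$. This paper asks whether a single estimator can have risk below $\Delta$ throughout a non-parametric family of distributions.

For $N(\mu,\sigma^2I)$ on $\mathbb{R}^p$, such an estimator exists exactly when $p\ge3$ \citep{stein,james}. For a known covariance matrix, \citet{bock} showed that shrinkage towards a point succeeds when $\Tr\Sigma>2\norm{\Sigma}$. Normal models with unknown covariance are treated by \citet{berger} and \citet{chetelat}. The extensions beyond normality rely on information about the noise. \citet{brown} takes its law to be known, \citet{shinozaki} uses independent coordinates with known moments, and \citet{xu} uses sign invariance. A large literature assumes spherical symmetry \citep[see][]{brandwein}. \citet{fathi} bound the risk of the James--Stein estimator when the noise has a suitable Stein kernel or zero-bias transform.

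In the non-parametric setting, the usual starting point is the family
\begin{equation}\label{Eq:scalar}
\hat\mu_\alpha=(1-\alpha)\hat\mu+\alpha f^*,
\end{equation}
where $f^*\in\HH$ is a fixed target. The best deterministic weight and its risk are
\[
\alpha_*=\frac{\Delta}{\Delta+\norm{\mu-f^*}^2},\qquad \Delta_{\alpha_*}=\Delta-\alpha_*\Delta .
\]
We call $\alpha_*\Delta$ the \emph{oracle gain}. \citet{muandet} observed that a fixed weight dominates $\hat\mu$ if an upper bound on $\norm{\mu-f^*}^2/\Delta$ is known. For the plug-in weight
\begin{equation}\label{Eq:plugin}
\tilde\alpha=\frac{\hat\Delta}{\hat\Delta+\norm{\hat\mu-f^*}^2},
\end{equation}
where $\hat\Delta$ is the unbiased estimator of $\Delta$, they bounded the risk by $\Delta_{\alpha_*}+\mathcal{O}(n^{-3/2})$ under exponential moment conditions. \citet{utpala} reduced the remainder to $\mathcal{O}(n^{-2})$ and extended the bound to integrals of higher order. When $\mu\ne f^*$, however, the oracle gain is itself of order $n^{-2}$. These bounds therefore do not say whether shrinkage helps, and Utpala and Sriperumbudur obtain exact improvement only for spherical normal data. The high-dimensional guarantees of \citet{wang} and \citet{blanchard} are likewise asymptotic or carry additive remainders.

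There are two obstacles to an exact result. The first is that some restriction on $\PP$ is unavoidable: the stepwise Bayes argument of \citet{meeden} shows that $\hat\mu$ is admissible in a model containing all finitely supported distributions. We will restrict only the \emph{effective dimension}
\[
d(\PP)=\Tr\Sigma/\norm{\Sigma}.
\]
The second obstacle is that $\hat\Delta$ and $\hat\mu$ are correlated under a skewed distribution. Take $f^*=0$, fix a bounded law for $\xi=r(X_1)-\mu$, and let $\norm\mu\to\infty$. Then
\begin{equation}\label{Eq:skew}
\E\norm{\hat\mu_{\tilde\alpha}-\mu}^2-\Delta=-\frac{2\,\E[\norm\xi^2\inp{\xi}{\mu}]}{n^2\norm\mu^2}+\mathcal{O}(\norm\mu^{-2}).
\end{equation}
The first term has order $\norm\mu^{-1}$ and may have either sign, whereas the oracle gain has order $\norm\mu^{-2}$.

\subsection{Contributions}
We prove that the Stein phenomenon holds without distributional assumptions, with the same threshold as in Bock's normal model. Theorem~\ref{Th:sharp} gives, for every $d>2$ and $n\ge n_0(d)$, an estimator whose risk is strictly below $\Delta$ for all $\PP$ with finite variance and $d(\PP)\ge d$. Its gain is at least a fixed fraction of the oracle gain. Theorem~\ref{Th:alln} covers every $n\ge3$: a tuning-free estimator $\check\mu$ satisfies
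\[
\E\norm{\check\mu-\mu}^2\le\Delta-\left(1-\frac{c_1}{\sqrt{d(\PP)}}\right)\alpha_*\Delta
\]
for an absolute constant $c_1$. To our knowledge, exact domination over these classes was not known for any $n$ or $d$.

Both estimators rest on the identity
\begin{equation}\label{Eq:wedge}
(\norm\xi^2I-\xi\otimes\xi)\,\xi=0 .
\end{equation}
If $\hat\Sigma$ is the sample covariance operator, \eqref{Eq:wedge} implies $\E[(\Tr[\hat\Sigma]I-\hat\Sigma)(\hat\mu-\mu)]=0$ for every $\PP$. Replacing the scalar $\Tr\hat\Sigma$ by the operator $\Tr[\hat\Sigma]I-\hat\Sigma$ thus removes the leading term of \eqref{Eq:skew}. A second term, built from third sample moments, handles heavy tails. Covariance-dependent shrinkage also appears in the spectral estimator of \citet{muandet}, but for a different purpose.

Theorem~\ref{Th:negative} shows what cannot be done. The threshold cannot be lowered to $d=2$, two observations never suffice, and no estimator of the form \eqref{Eq:scalar} with a data-dependent weight $\alpha\ge0$ is strictly better throughout the class, however large $d$ is. In particular, the estimator given by \eqref{Eq:plugin} is sometimes strictly worse than $\hat\mu$. For normal data that estimator does dominate. Theorem~\ref{Th:normal} proves this for arbitrary unknown covariance of large enough effective dimension, which answers a question of \citet{utpala}.

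Our results concern integrals of order one, and we do not treat $U$-statistics of higher order. The constants in Theorems~\ref{Th:sharp} and \ref{Th:alln} are very large, and we have not tried to optimize them.

\section{Definitions and Notation}\label{Sec:notation}
All our estimators depend on the data through $r(X_1),\ldots,r(X_n)$. From now on we therefore take $\mathcal{X}=\HH$ and $r(x)=x$, and write $\bar X$ for $\hat\mu$. For $x,y\in\HH$, $x\otimes y$ is the operator $z\mapsto\inp{y}{z}x$. The norm of an operator is its operator norm, and $\Sigma=\E[(X_1-\mu)\otimes(X_1-\mu)]$. For $d\ge1$, let
\[
\mathscr{P}_d=\left\{\PP:\ \E\norm{X_1}^2<\infty,\ \Sigma\ne0,\ \Tr\Sigma\ge d\norm\Sigma\right\}.
\]
Thus $\mathscr{P}_1$ consists of all distributions with finite, non-zero variance. An estimator is a measurable map $\HH^n\to\HH$, and it \emph{strictly dominates} $\bar X$ on $\mathscr{P}_d$ if its risk is less than $\Delta$ at every $\PP\in\mathscr{P}_d$. With $\tilde X_i=X_i-\bar X$, define
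\[
\hat S=\sum_{i=1}^n\tilde X_i\otimes\tilde X_i,\qquad \hat R=\Tr\hat S,\qquad \hat J=\sum_{i=1}^n\norm{\tilde X_i}^2\tilde X_i,\qquad \hat\Delta=\frac{\hat R}{n(n-1)} .
\]
A ratio whose numerator vanishes is taken to be $0$.

\section{Main Results}\label{Sec:main}
We begin with the result that reaches the optimal threshold. Given $d>2$, set
\begin{equation}\label{Eq:constants}
\theta=\frac12-\frac1d,\qquad\gamma=\frac{\theta^2}{340},\qquad B=\exp\left(\frac{1.7\times10^6}{\theta^4}\right),\qquad\epsilon=\frac{\theta}{4B^2}.
\end{equation}
With $W=n(\bar X-f^*)$, define
\begin{equation}\label{Eq:tilde-mu}
\tilde\mu=\bar X-\frac\epsilon n\left[\frac{(\hat RI-\hat S)W}{\norm W^2+\hat R}+\gamma\,\frac{\hat J}{\hat R}\log\frac{\norm W^2+B\hat R}{\norm W^2+\hat R}\right],
\end{equation}
and $\tilde\mu=\bar X$ if $\hat R=0$. The first term in the bracket produces the Stein effect when no small group of observations accounts for much of $\hat R$. When such a group is present, the second term gains by pulling it towards the rest of the sample. The following theorem is proved in Section~\ref{Sec:proof-sharp}.

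\begin{theorem}\label{Th:sharp}
Let $\HH$ be a separable Hilbert space, $f^*\in\HH$, $d>2$ and $n\ge n_0(d):=16B^2/\theta^2$. Then for every $\PP\in\mathscr{P}_d$,
\[
\E\norm{\tilde\mu-\mu}^2\le\Delta-\frac{\theta^2}{32B^2}\,\alpha_*\Delta<\Delta .
\]
\end{theorem}

\begin{remark}
(i) Neither $\tilde\mu$ nor $n_0(d)$ depends on $\PP$. One estimator and one sample size serve the whole class, in which skewness, kurtosis and $\norm{\mu-f^*}^2/\Delta$ are unbounded or infinite.

(ii) With $d=3$, the theorem covers every distribution on $\mathbb{R}^p$, $p\ge3$, whose coordinates are uncorrelated and have a common unknown variance. This is the James--Stein theorem for large $n$ with normality removed.

(iii) Given the size of $B$, the theorem locates the threshold and is not a recommendation to use \eqref{Eq:tilde-mu}.
\end{remark}

When the effective dimension is large, a simpler estimator works for all $n\ge3$. The $U$-statistic
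\[
\hat v=\frac{1}{n(n-1)(n-2)}\sum_{i<j}\ \sum_{l\ne i,j}\inp{X_i-X_j}{X_l-f^*}(X_i-X_j)
\]
is unbiased for $\Sigma(\mu-f^*)$. We use it to correct the direction of shrinkage, and set
\begin{equation}\label{Eq:check-mu}
\hat u=\bar X-f^*-\frac{\hat v}{n\hat\Delta},\qquad
\check\mu=\bar X-\frac{\hat\Delta}{\max\{\hat\Delta,\ \norm{\bar X-f^*}^2,\ \norm{\hat u}^2\}}\,\hat u .
\end{equation}
If $\hat v$ is replaced by $0$, this is a positive-part James--Stein estimator. The next result is proved in Section~\ref{Sec:proof-alln}.

\begin{theorem}\label{Th:alln}
There is an absolute constant $c_1$ such that for every separable Hilbert space $\HH$, every $f^*\in\HH$, every $n\ge3$ and every $\PP\in\mathscr{P}_1$,
\[
\E\norm{\check\mu-\mu}^2\le\Delta-\left(1-\frac{c_1}{\sqrt{d(\PP)}}\right)\alpha_*\Delta .
\]
In particular, $\check\mu$ strictly dominates $\bar X$ on $\mathscr{P}_d$ for all $d>c_1^2$ and all $n\ge3$.
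\end{theorem}

\begin{remark}
(i) The bound equals $\Delta_{\alpha_*}+c_1d(\PP)^{-1/2}\alpha_*\Delta$. For $\mu\ne f^*$ the remainder is $\mathcal{O}(n^{-2})$, as in \citet[Theorem 2]{utpala}. Here it needs only a finite variance, and it is a small multiple of the oracle gain when $d(\PP)$ is large.

(ii) The leading coefficient $1$ is optimal, because $\alpha_*\Delta=\Delta$ when $\mu=f^*$.
\end{remark}

\begin{example}[Kernel mean element]
Let $r(x)=K(\cdot,x)$ for a reproducing kernel $K$, and let $X,X'$ be independent draws from $\PP$. Bounding $\norm\Sigma$ by the Hilbert--Schmidt norm of $\E[r(X)\otimes r(X)]$ gives
\[
d(\PP)\ge\frac{\E K(X,X)-\E K(X,X')}{\sqrt{\E K(X,X')^2}} .
\]
For a Gaussian kernel and an atomless $\PP$, the right side tends to infinity as the bandwidth tends to $0$. Moreover $\hat v=\frac{1}{n-1}\hat S(\bar X-f^*)-\frac{1}{(n-1)(n-2)}\hat J$. So for $f^*=0$, $\check\mu$ is a weighted sum of the functions $K(\cdot,X_i)$, with weights computable from the Gram matrix in $\mathcal{O}(n^2)$ operations.
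\end{example}

\begin{example}[Multinomial probabilities]
If $r(j)$ is the $j$th unit vector of $\ell^2(\mathbb{N})$, then $\mu=(p_j)_j$ and $d(\PP)\ge(1-\max_jp_j)/\max_jp_j$. For any $q<1/3$ and all large $n$, the empirical frequencies are therefore strictly dominated on $\{\max_jp_j\le q\}$.
\end{example}

The following result, proved in Section~\ref{Sec:proof-negative}, shows that the conditions $d>2$ and $n\ge3$, and the change of direction, are all necessary.

\begin{theorem}\label{Th:negative}
\begin{itemize}
\item[(i)] If $\dim\HH\ge2$, then for no $n$ does an estimator strictly dominate $\bar X$ on $\mathscr{P}_2$.
\item[(ii)] Let $n\le2$ and $\dim\HH>d$. An estimator whose risk is at most $\Delta$ at every $\PP\in\mathscr{P}_d$ is identically equal to $\bar X$.
\item[(iii)] Let $n\ge1$, $\dim\HH\ge\lceil d\rceil+1$, and let $\hat\alpha:\HH^n\to[0,\infty)$ be any statistic. There is a finitely supported $\PP\in\mathscr{P}_d$ at which $\E\norm{(1-\hat\alpha)\bar X+\hat\alpha f^*-\mu}^2\ge\Delta$, with strict inequality unless $\hat\alpha=0$ almost surely.
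\end{itemize}
\end{theorem}

The three theorems combine as follows (see Section~\ref{Sec:proof-cor}).

\begin{corollary}\label{Cor:threshold}
Let $\HH$ be infinite dimensional, and let $d_n^*$ be the infimum of those $d$ for which $\bar X$ is strictly dominated on $\mathscr{P}_d$ at sample size $n$. Then $d_1^*=d_2^*=\infty$ and, for an absolute constant $c_2$,
\[
2\le d_n^*\le2+\frac{c_2}{(\log n)^{1/4}}\qquad\text{for all }n\ge3 .
\]
\end{corollary}

We do not know whether $d_n^*=2$ for some finite $n$.

\section{Normal Mean Estimation}\label{Sec:normal}
Under normality, $\hat\Delta$ is independent of $\bar X$ and the term \eqref{Eq:skew} is absent. \citet[Theorems 5 and 6]{utpala} showed that the weight \eqref{Eq:plugin} then gives exact improvement if $\Sigma=\sigma^2I$, and they left the non-spherical case open. Their conditions remain sufficient for every $\Sigma$ once the dimension is replaced by the effective dimension. The proof, in Section~\ref{Sec:proof-normal}, is a short variant of the classical argument.

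\begin{theorem}\label{Th:normal}
Let $\PP$ be a Gaussian measure on $\HH$ with unknown mean and covariance $\Sigma\neq0$. Let $n\ge2$ and $c\in(0,2)$. If
\[
d(\PP)\ge\frac{4}{2-c}+\frac{2c}{(n-1)(2-c)},
\]
then $\E\norm{\hat\mu_{c\tilde\alpha}-\mu}^2<\Delta$. In particular, $\hat\mu_{\tilde\alpha}$ improves on $\bar X$ whenever $d(\PP)\ge4+\frac2{n-1}$.
\end{theorem}

By Theorem~\ref{Th:negative}(iii), normality cannot be dropped from this statement.

\section{Proofs}\label{Sec:proofs}
After a translation we may assume $f^*=0$. Throughout, write
\begin{gather*}
\xi_i=X_i-\mu,\qquad\rho_i=\norm{\xi_i}^2,\qquad Z=\sum_i\xi_i,\qquad\nu=n\mu,\qquad W=\nu+Z,\\
\sigma^2=n\Tr\Sigma,\qquad D=\norm\nu^2+\sigma^2=\E\norm W^2,\qquad\Gamma=\frac{\sigma^4}{D}=n^2\alpha_*\Delta .
\end{gather*}
Note that $\alpha_*=\sigma^2/D$. For any square integrable statistic $g$,
\begin{equation}\label{Eq:gain}
n^2\left(\Delta-\E\norm{\bar X-g/n-\mu}^2\right)=\E\left[2\inp Zg-\norm g^2\right].
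\end{equation}
If $\PP\in\mathscr{P}_d$ and $\Phi$ is a random positive trace class operator independent of $\xi_i$, then
\begin{equation}\label{Eq:dim}
\E\inp{\xi_i}{\Phi\xi_i}=\E\Tr[\Sigma\Phi]\le\frac1d\,\E[\rho_i\Tr\Phi].
\end{equation}

\subsection{Proof of Theorem~\ref{Th:sharp}}\label{Sec:proof-sharp}
We first analyze the two terms of \eqref{Eq:tilde-mu} with the observations centered at $\mu$ instead of $\bar X$. Let
\[
S=\sum_i\xi_i\otimes\xi_i,\qquad R=\sum_i\rho_i,\qquad F=\sum_i\rho_i^2,\qquad J=\sum_i\rho_i\xi_i,\qquad A=RI-S,
\]
and for $b\ge1$,
\[
Q_b=\norm W^2+bR,\qquad g_0=\frac{AW}{Q_1},\qquad h_b=\frac{J}{Q_b},\qquad M=\E\frac{R^2}{Q_1}.
\]
The Cauchy--Schwarz inequality gives $\norm J\le\sum_i\rho_i^{3/2}\le\sqrt{RF}$. Both $g_0$ and $h_b$ have norm at most $\sqrt R$, and every expectation below is finite.

A superscript $(i)$ means that $\xi_i$ has been replaced by $0$. For example, $W^{(i)}=W-\xi_i$ and $R^{(i)}=R-\rho_i$. Such quantities are independent of $\xi_i$, so we have the leave-one-out identity familiar from Stein's method,
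\begin{equation}\label{Eq:loo}
\E\inp Zh=\sum_i\E\inp{\xi_i}{h-h^{(i)}},\qquad h\in\{g_0,h_b\}.
\end{equation}
Since $Q_b\le2Q_b^{(i)}+3b\rho_i$ and $bR^{(i)}\le Q_b^{(i)}$, we have $R^{(i)}Q_b\le(2R^{(i)}+3\rho_i)Q_b^{(i)}$. Hence
\begin{equation}\label{Eq:ratio}
\frac{R^{(i)}}{Q_b^{(i)}}\le\min\left\{1,\frac{3R}{Q_b}\right\}.
\end{equation}

The first lemma says that $g_0$ has the desired effect up to an error that is small when $F\ll R^2$.

\begin{lemma}\label{Lem:main}
If $\PP\in\mathscr{P}_d$ with $d>2$, then $\E\inp Z{g_0}\ge\theta M-50\,\E\big[R\sqrt F/Q_1\big]$.
\end{lemma}

\begin{proof}
Write $Q=Q_1$, $\tau_i=\sqrt{\rho_iR}/Q$ and $\mathcal{F}=R\sqrt F/Q$, so that $\sum_i\rho_i\tau_i\le\mathcal{F}$. We have
\[
Q-Q^{(i)}=2\inp{W^{(i)}}{\xi_i}+2\rho_i=2\inp W{\xi_i}.
\]
Thus $|Q-Q^{(i)}|\le2\sqrt{\rho_iQ^{(i)}}+2\rho_i$, and $R^{(i)}|1/Q-1/Q^{(i)}|\le4\tau_i$. The operators $A^{(i)}$ and $S^{(i)}$ have norm at most $R^{(i)}$. The operators $A-A^{(i)}$ and $S-S^{(i)}$ have norm at most $\rho_i\le Q\tau_i$. Therefore
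\begin{equation}\label{Eq:five}
\max\left\{\left\lVert\frac AQ-\frac{A^{(i)}}{Q^{(i)}}\right\rVert,\ \left\lVert\frac SQ-\frac{S^{(i)}}{Q^{(i)}}\right\rVert,\ \left|\frac RQ-\frac{R^{(i)}}{Q^{(i)}}\right|\right\}\le5\tau_i .
\end{equation}
By \eqref{Eq:five} and \eqref{Eq:ratio},
\begin{equation}\label{Eq:gdiff}
\norm{g_0-g_0^{(i)}}\le5\tau_i\norm W+\frac{R^{(i)}}{Q^{(i)}}\sqrt{\rho_i}\le5\tau_i\sqrt Q+\sqrt{\frac{3R\rho_i}{Q}}\le7\tau_i\sqrt Q .
\end{equation}

Identity \eqref{Eq:wedge} gives $A\xi_i=A^{(i)}\xi_i$, so $Q\inp{\xi_i}{g_0}=Q^{(i)}\inp{\xi_i}{g_0^{(i)}}+\inp{\xi_i}{A\xi_i}$. It follows that
\[
\inp{\xi_i}{g_0-g_0^{(i)}}=\frac{\inp{\xi_i}{A\xi_i}-2\inp W{\xi_i}\inp{\xi_i}{g_0^{(i)}}}{Q}.
\]
By \eqref{Eq:gdiff}, replacing $g_0^{(i)}$ by $g_0$ on the right costs at most $14\rho_i\tau_i$. Put $u=W/\sqrt Q$ and sum over $i$ to get
\[
\sum_i\inp{\xi_i}{g_0-g_0^{(i)}}\ge\frac{R^2-\Tr[S^2]-2\inp u{SAu}}{Q}-14\mathcal{F}.
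\]
Since $(S-\frac RdI)^2$ is positive and $\norm u\le1$, we have $\inp u{SAu}\le\frac{R^2}{d^2}+(1-\frac2d)R\inp u{Su}$. So by \eqref{Eq:loo},
\begin{equation}\label{Eq:main-step}
\E\inp Z{g_0}\ge\left(1-\frac2{d^2}\right)M-\E\frac{\Tr[S^2]}{Q}-2\left(1-\frac2d\right)\E\frac{R\inp u{Su}}{Q}-14\,\E\mathcal{F}.
\end{equation}

It remains to bound the two middle terms. Using \eqref{Eq:five}, then \eqref{Eq:dim}, then \eqref{Eq:five} again,
\[
\E\frac{\Tr[S^2]}{Q}=\sum_i\E\frac{\inp{\xi_i}{S\xi_i}}{Q}\le\frac1d\sum_i\E\frac{\rho_iR^{(i)}}{Q^{(i)}}+5\,\E\mathcal{F}\le\frac Md+7.5\,\E\mathcal{F}.
\]
Next, the vector $(W,\xi_1,\ldots,\xi_n)\in\HH^{n+1}$ has norm $\sqrt Q$, and it moves by $\sqrt{2\rho_i}$ when $\xi_i$ is set to $0$. Normalizing it gives $\norm{u-u^{(i)}}\le2\sqrt{2\rho_i/Q}$. Together with \eqref{Eq:five} and $R\le Q$, this yields
\[
\frac RQ\inp u{\xi_i}^2\le\frac{R^{(i)}}{Q^{(i)}}\inp{u^{(i)}}{\xi_i}^2+(4\sqrt2+5)\rho_i\tau_i .
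\]
Summing, and applying \eqref{Eq:dim} and \eqref{Eq:five} as before, we get $\E[R\inp u{Su}/Q]\le M/d+13.5\,\E\mathcal{F}$. In \eqref{Eq:main-step} the coefficient of $M$ becomes $(1-\frac1d)(1-\frac2d)\ge\theta$, and the error is at most $(14+7.5+27)\E\mathcal{F}$.
\end{proof}

The second lemma says that $h_b$ gains a term involving $F$, which can pay for that error.

\begin{lemma}\label{Lem:comp}
If $\PP\in\mathscr{P}_d$ with $d>2$, then for every $b\ge1$,
\[
\E\inp Z{h_b}\ge\frac\theta2\,\E\frac F{Q_b}-\frac{85}\theta\,\E\frac{R^3}{Q_b^2}.
\]
\end{lemma}

\begin{proof}
Write $Q=Q_b$ and $\mathcal{E}=\sqrt F\,(R/Q)^{3/2}$. We have
\begin{equation}\label{Eq:hdiff}
\sum_i\inp{\xi_i}{h_b-h_b^{(i)}}=\frac FQ-\sum_i\inp{\xi_i}{J^{(i)}}\left(\frac1{Q^{(i)}}-\frac1Q\right).
\end{equation}
Indices with $R^{(i)}=0$ contribute nothing to the last sum and are omitted from now on. For the others,
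\begin{equation}\label{Eq:delta}
\frac1{Q^{(i)}}-\frac1Q=\frac{b\rho_i}{QQ^{(i)}}+\delta_i,\qquad|\delta_i|\le\frac{\sqrt{\rho_i}}{Q}\left(\frac{2}{\sqrt{Q^{(i)}}}+\frac{\sqrt{\rho_i}}{Q^{(i)}}\right).
\end{equation}
We claim that
\begin{equation}\label{Eq:seven}
\sum_i\rho_iR^{(i)}|\delta_i|\le7\mathcal{E},\qquad\sum_i\sqrt{\rho_i}\,\norm{J^{(i)}}\,|\delta_i|\le7\mathcal{E}.
\end{equation}
For the first bound, \eqref{Eq:ratio} and $\rho_i\le R\le Q$ give $R^{(i)}|\delta_i|\le(2\sqrt3+3)\sqrt{\rho_i}\,R/Q^{3/2}$, and $\sum_i\rho_i^{3/2}\le\sqrt{RF}$. For the second, note that $\norm{J^{(i)}}\le\sqrt{R^{(i)}F}$. Also $\sqrt{\rho_i}\norm{J^{(i)}}\le R^{(i)}\sqrt F$, because $\rho_j\le\sqrt F$ for all $j$. By \eqref{Eq:ratio}, the $i$th summand is then at most $(2\sqrt3+3)\rho_i\sqrt{FR}/Q^{3/2}$.

Let $v_i=J^{(i)}/R^{(i)}$ and $m_i=F^{(i)}/R^{(i)}$, so that $\norm{v_i}^2\le m_i\le R^{(i)}$. Since $bR^{(i)}\le Q^{(i)}$,
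\[
\frac{b\rho_i|\inp{\xi_i}{J^{(i)}}|}{QQ^{(i)}}\le\frac{\rho_i|\inp{\xi_i}{v_i}|}{Q}\le\frac{\rho_i^2}{2Q}+\frac{\inp{\xi_i}{v_i}^2}{2Q}.
\]
By \eqref{Eq:delta}, $1/Q\le1/Q^{(i)}+|\delta_i|$. Hence \eqref{Eq:dim} and \eqref{Eq:seven} give
\[
\E\sum_i\frac{\inp{\xi_i}{v_i}^2}{Q}\le\frac1d\,\E\sum_i\frac{\rho_im_i}{Q^{(i)}}+7\,\E\mathcal{E}.
\]
Using \eqref{Eq:delta} once more, with $bm_i\le Q^{(i)}$ and the inequality $\sum_i\rho_im_i\le F$ from Lemma~\ref{Lem:rearr},
\[
\sum_i\frac{\rho_im_i}{Q^{(i)}}\le\sum_i\frac{\rho_im_i}{Q}+\sum_i\frac{\rho_i^2}{Q}\cdot\frac{bm_i}{Q^{(i)}}+7\mathcal{E}\le\frac{2F}{Q}+7\mathcal{E}.
\]
Substituting these bounds in \eqref{Eq:hdiff} and using \eqref{Eq:loo}, we obtain
\[
\E\inp Z{h_b}\ge\left(1-\frac12-\frac1d\right)\E\frac FQ-\left(7+\frac72+\frac7{2d}\right)\E\mathcal{E}\ge\theta\,\E\frac FQ-13\,\E\mathcal{E}.
\]
The lemma follows from $13\mathcal{E}\le\frac\theta2\frac FQ+\frac{85}\theta\frac{R^3}{Q^2}$.
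\end{proof}

We now prove the theorem in three steps.

\medskip\noindent\emph{Step 1: Integration over $b$.} As with the logarithmic cutoff of planar potential theory, spreading the correction over many scales increases its gain while its cost stays bounded. Indeed,
\[
\int_1^B\frac F{Q_b}\,db\ge\frac F{Q_1}\log B,\qquad\int_1^\infty\frac{R^3}{Q_b^2}\,db=\frac{R^2}{Q_1}.
\]
Let $g^\circ=g_0+\gamma\int_1^Bh_b\,db$. By Lemmas~\ref{Lem:main} and \ref{Lem:comp}, the inequality $50R\sqrt F\le\frac\theta4R^2+\frac{2500}\theta F$, and \eqref{Eq:constants},
\begin{equation}\label{Eq:linear}
\E\inp Z{g^\circ}\ge\left(\frac{3\theta}4-\frac{85\gamma}\theta\right)M+\left(\frac{\gamma\theta\log B}{2}-\frac{2500}\theta\right)\E\frac F{Q_1}=\frac\theta2M .
\end{equation}

\medskip\noindent\emph{Step 2: Centering at $\bar X$.} Let $\hat Q_b=\norm W^2+b\hat R$, $\hat g_0=(\hat RI-\hat S)W/\hat Q_1$ and $\hat h_b=\hat J/\hat Q_b$. The bracket in \eqref{Eq:tilde-mu} is $g=\hat g_0+\gamma\int_1^B\hat h_b\,db$. We have $\hat S=S-Z\otimes Z/n$, $\hat Q_b=Q_b-b\norm Z^2/n$ and $\norm Z^2\le nR$. By \eqref{Eq:wedge}, $(\hat RI-\hat S)Z=AZ$. Since $\norm{\hat g_0}\le\frac12\sqrt{\hat R}$,
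\[
|\inp Z{\hat g_0-g_0}|=|\inp Z{\hat g_0}|\,\frac{\norm Z^2}{nQ_1}\le\frac{R\norm Z^2}{2\sqrt n\,Q_1}.
\]
Expanding the definition of $\hat J$ gives $\hat J=J-\frac1n(RI+2S)Z+\frac2{n^2}\norm Z^2Z$, so $\norm{\hat J-J}\le5R\norm Z/n$. Also $b\norm{\hat h_b}\le\sqrt{\hat R}$. Hence
\[
|\inp Z{\hat h_b-h_b}|\le\norm Z\,\frac{\norm{\hat J-J}+b\norm{\hat h_b}\norm Z^2/n}{Q_b}\le\frac{6R\norm Z^2}{\sqrt n\,Q_1}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{Eq:M}
M\ge\frac{(\E R)^2}{\E Q_1}=\frac{\sigma^4}{D+\sigma^2}\ge\frac\Gamma2 .
\end{equation}
The variable $e=\norm Z^2-R=\sum_{i\ne j}\inp{\xi_i}{\xi_j}$ has $\E e^2=2n(n-1)\Tr[\Sigma^2]\le2\sigma^4$. Lemma~\ref{Lem:weight}, applied with $T=R$ and $Q=Q_1$, therefore gives
\[
\E\frac{R\norm Z^2}{Q_1}\le M+\E[|e|\Psi]\le M+\sqrt{2\Gamma}\,(4\sqrt M+11\sqrt\Gamma)\le41M .
\]
As $\gamma\le1/1360$, $B\ge41$ and $n\ge16B^2/\theta^2$, we conclude that
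\[
\E|\inp Z{g-g^\circ}|\le\frac{41(\frac12+6\gamma B)}{\sqrt n}M\le\frac{B}{\sqrt n}M\le\frac\theta4M .
\]
With \eqref{Eq:linear}, this shows that $\E\inp Zg\ge\theta M/4$.

\medskip\noindent\emph{Step 3: The quadratic term.} Both $\norm{\hat g_0}^2$ and $\norm{\hat h_b}^2$ are at most $\hat R^2/\hat Q_1$. This is at most $R^2/Q_1$, because $x\mapsto x^2/(\norm W^2+x)$ is increasing. So $\E\norm g^2\le(1+\gamma B)^2M\le B^2M$. By \eqref{Eq:gain} and \eqref{Eq:M},
\[
n^2\left(\Delta-\E\norm{\tilde\mu-\mu}^2\right)\ge\frac{\epsilon\theta}2M-\epsilon^2B^2M=\frac{\theta^2}{16B^2}M\ge\frac{\theta^2}{32B^2}\Gamma .
\]
This proves the theorem.\qed

\subsection{Proof of Theorem~\ref{Th:alln}}\label{Sec:proof-alln}
Let $d=d(\PP)$. For $i<j$, let $\Pi_{ij}$ be the orthogonal projection onto the span of $\xi_i-\xi_j$, let $\Pi_{ij}^\perp=I-\Pi_{ij}$, and set
\[
w_{ij}=\frac{\norm{\xi_i-\xi_j}^2}{n-1},\qquad Y_{ij}=\frac n{n-2}\sum_{l\ne i,j}\xi_l .
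\]
Sums involving these symbols run over $i<j$. Put $T=n^2\hat\Delta$ and $\widetilde W=n\hat u$. Then $T=\sum w_{ij}$, $\E T=\sigma^2$ and $n^2\hat v=\sum w_{ij}\Pi_{ij}(\nu+Y_{ij})$. For $T>0$ it follows that
\begin{equation}\label{Eq:Wtilde}
\widetilde W=W-\sum\frac{w_{ij}}T\Pi_{ij}(\nu+Y_{ij})=\sum\frac{w_{ij}}T\left[\Pi_{ij}^\perp W+\Pi_{ij}(Z-Y_{ij})\right].
\end{equation}
The estimator is $\check\mu=\bar X-g/n$, where
\[
g=\frac{T\widetilde W}Q,\qquad Q=\max\{T,\norm W^2,\norm{\widetilde W}^2\}.
\]
In this proof, $M=\E[T^2/Q]$, which is at most $\sigma^2$. Write $\nu=\norm\nu a$ with $\norm a=1$, and define
\begin{gather*}
e=\norm Z^2-T,\qquad\Lambda=\sum w_{ij}\inp Z{\Pi_{ij}^\perp\nu},\qquad U_1=\sum w_{ij}\norm{\Pi_{ij}Y_{ij}}^2,\\
U_2=\sum w_{ij}\inp Z{\Pi_{ij}^\perp a}^2,\qquad U_3=\sum w_{ij}\norm{\Pi_{ij}(\nu+Y_{ij})}^2,\qquad\mathcal{D}=|e|+\sqrt{U_1}+\sqrt{U_2}.
\end{gather*}
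Lemma~\ref{Lem:pairs} shows that $\norm{Z-Y_{ij}}\le2\sqrt T$, that $\E\Lambda=0$, and that $(\E\mathcal{D}^2)^{1/2}\le5\sigma^2/\sqrt d$. By \eqref{Eq:Wtilde} and convexity,
\begin{equation}\label{Eq:Qrange}
\norm W^2\le Q\le\norm W^2+4T .
\end{equation}
Let $\Psi$ be the variable of Lemma~\ref{Lem:weight} for this $T$ and $Q$. In Steps 1 and 2 we assume $T>0$. Their conclusion \eqref{Eq:pointwise} is trivial when $T=0$.

\medskip\noindent\emph{Step 1: The main term.} By \eqref{Eq:Wtilde}, $\inp Z{T\widetilde W}=\Lambda+\Theta$, where
\[
\Theta=T\norm Z^2-\sum w_{ij}\inp Z{\Pi_{ij}Y_{ij}}=\sum w_{ij}\left[\norm{\Pi_{ij}^\perp Z}^2+\inp Z{\Pi_{ij}(Z-Y_{ij})}\right].
\]
If $\norm Z^2\le2T$, the first expression gives $\Theta\ge T^2+Te-\norm Z\sqrt{TU_1}\ge T^2-\sqrt2\,T\mathcal{D}$. If $\norm Z^2>2T$, then $T<e$ and $\norm Z^2<2e$, and the second expression gives
\[
\Theta\ge-2T^{3/2}\norm Z\ge-2\sqrt2\,Te\ge T^2-(2\sqrt2+1)Te .
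\]
In both cases $\Theta\ge T^2-4T\mathcal{D}$. Since $\norm g^2\le T^2/Q$ and $T/Q\le\Psi$,
\begin{equation}\label{Eq:step1}
2\inp Zg-\norm g^2\ge\frac{T^2}Q+\frac{2\Lambda}Q-8\mathcal{D}\Psi .
\end{equation}

\medskip\noindent\emph{Step 2: The skewness term.} We claim that
\begin{equation}\label{Eq:Lambda}
|\Lambda|\left|\frac1Q-\frac1D\right|\le5\mathcal{D}\Psi .
\end{equation}
We use the two bounds $|\Lambda|\le\norm\nu\sqrt{TU_2}$ and $|\Lambda|\le T\norm Z\norm\nu$.

Suppose first that $Q\ge D/16$. By \eqref{Eq:Qrange},
\[
|\sqrt Q-\sqrt D|\le2\sqrt T+\norm Z+\sigma\le3\sqrt T+\sqrt{|e|}+\sigma .
\]
Also $|1/Q-1/D|\le5|\sqrt Q-\sqrt D|/(D\sqrt Q)$ and $|\Lambda|\le\sqrt{DT}\,\mathcal{D}$. So the left side of \eqref{Eq:Lambda} is at most
\[
\frac{5\mathcal{D}\sqrt T\,(3\sqrt T+\sqrt{|e|}+\sigma)}{\sqrt{QD}}\le\frac{5\mathcal{D}\,(4T+|e|+\sigma^2)}{\sqrt{QD}}\le5\mathcal{D}\Psi .
\]

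Suppose next that $Q<D/16$. Then $\Psi\ge1$, and it suffices to show that $|\Lambda|/Q\le5\mathcal{D}$. Lemma~\ref{Lem:weight} gives $\norm\nu\le2\sqrt Q+\sqrt{|e|}$. If $|e|\le Q$, then $|\Lambda|/Q\le3\sqrt{U_2}$. If $|e|>Q$, then $|\Lambda|/Q\le\norm Z\norm\nu\le3\sqrt2\,|e|$. This proves \eqref{Eq:Lambda}.

Combining \eqref{Eq:step1} and \eqref{Eq:Lambda},
\begin{equation}\label{Eq:pointwise}
2\inp Zg-\norm g^2\ge\frac{T^2}Q+\frac{2\Lambda}D-18\mathcal{D}\Psi .
\end{equation}
Now take expectations. By $\E\Lambda=0$, the Cauchy--Schwarz inequality and Lemma~\ref{Lem:weight}, there is an absolute constant $c'$ such that
\begin{equation}\label{Eq:almost}
\E\left[2\inp Zg-\norm g^2\right]\ge M-\frac{90\sqrt\Gamma\,(4\sqrt M+11\sqrt\Gamma)}{\sqrt d}\ge\left(1-\frac1{\sqrt d}\right)M-\frac{c'\,\Gamma}{\sqrt d}.
\end{equation}

\medskip\noindent\emph{Step 3: Comparison with the oracle gain.} Let $N=(T-\norm W^2)_++4\sqrt{U_3/\alpha_*}$. We claim that
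\begin{equation}\label{Eq:tangent}
\frac{T^2}Q\ge2\alpha_*T-\alpha_*^2\left(\norm W^2+N\right).
\end{equation}
If $2T\le\alpha_*\norm W^2$, the right side is not positive. Otherwise $\norm W^2<2T/\alpha_*$, and $\norm{\widetilde W}^2\le6T/\alpha_*$ by \eqref{Eq:Qrange}. Since $\norm{\widetilde W-W}\le\sqrt{U_3/T}$ by \eqref{Eq:Wtilde},
\[
\norm{\widetilde W}^2-\norm W^2\le(\sqrt2+\sqrt6)\sqrt{U_3/\alpha_*}.
\]
Thus $Q\le\norm W^2+N$, and \eqref{Eq:tangent} follows from $(T-\alpha_*Q)^2\ge0$.

Next, $T-\norm W^2=-e-2\norm\nu\inp Za-\norm\nu^2\le|e|+\inp Za^2$. By Lemma~\ref{Lem:pairs},
\[
\E N\le\frac{\sqrt3\,\sigma^2}{\sqrt d}+\frac{\sigma^2}d+\frac{4\sqrt3\,D}{\sqrt d}\le\frac{10D}{\sqrt d}.
\]
Taking expectations in \eqref{Eq:tangent} gives $M\ge(1-10/\sqrt d)\Gamma$. With \eqref{Eq:almost} and \eqref{Eq:gain}, this proves the theorem with $c_1=c'+11$.\qed

\subsection{Proof of Theorem~\ref{Th:negative}}\label{Sec:proof-negative}
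(i) Fix a two-dimensional subspace of $\HH$. The laws $N(\mu,I_2)$ on it belong to $\mathscr{P}_2$. Suppose an estimator has risk below $\Delta$ at all of them. Project it onto the subspace and take its conditional expectation given the sufficient statistic $\bar X$. Neither operation increases the risk. This contradicts the admissibility of the usual estimator of a bivariate normal mean under squared error loss \citep{stein}.

\medskip\noindent(ii) Write the estimator as $\bar X-g$, and fix an integer $m$ with $d<m\le\dim\HH$. Given $x\in\HH$ and orthogonal vectors $v_1,\ldots,v_m$ of common length $\ell>0$, let
\[
\PP_t=(1-t)\delta_x+\frac tm\sum_{j=1}^m\delta_{x+v_j}.
\]
Its covariance has trace $t\ell^2(1-t/m)$ and norm at most $t\ell^2/m$, so $\PP_t\in\mathscr{P}_d$ for small $t>0$. By assumption, $G(t):=\E[2\inp{\bar X-\mu}g-\norm g^2]\ge0$ under $\PP_t$. As $t\to0$, $G(t)\to-\norm{g(x,\ldots,x)}^2$. Hence $g(x,\ldots,x)=0$ for all $x$, which settles the case $n=1$. For $n=2$, dividing $G(t)$ by $t$ and letting $t\to0$ gives
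\[
\sum_{j=1}^m\inp{v_j}{g(x,x+v_j)+g(x+v_j,x)}\ge\sum_{j=1}^m\left(\norm{g(x,x+v_j)}^2+\norm{g(x+v_j,x)}^2\right).
\]
Apply this at every vertex $x$ of an $m$-dimensional cube, with $v_1,\ldots,v_m$ the edges leaving $x$, and add the inequalities. Each edge occurs twice with opposite orientations, so the left sides sum to $0$. Thus $g$ vanishes on the pair of endpoints of every edge. Any two distinct points of $\HH$ are the endpoints of an edge of such a cube, so $g\equiv0$.

\medskip\noindent(iii) Let $m=\lceil d\rceil$ and $s=1/(m+2)$, and let $u_0,\ldots,u_m$ be orthonormal. Define
\[
v_j^\pm=-su_0\pm s\sqrt m\,u_j,\qquad\PP_t=(1-t)\delta_{u_0}+\frac t{2m}\sum_{j=1}^m\left(\delta_{u_0+v_j^+}+\delta_{u_0+v_j^-}\right).
\]
The covariance is $ts^2[(1-t)u_0\otimes u_0+\sum_{j\ge1}u_j\otimes u_j]$, so $\PP_t\in\mathscr{P}_d$ for $t\in(0,1)$. The quantity $\Delta$ minus the risk of $(1-\hat\alpha)\bar X$ equals
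\begin{equation}\label{Eq:scalar-gain}
\E\left[2\hat\alpha\inp{\bar X-\mu}{\bar X}-\hat\alpha^2\norm{\bar X}^2\right].
\end{equation}
If $\hat\alpha(u_0,\ldots,u_0)>0$, this has a negative limit as $t\to0$, and we are done. Otherwise, consider a sample in which a proportion $q>0$ of the observations differ from $u_0$. Then
\[
\inp{\bar X-u_0}{\bar X}=\inp{\bar X-u_0}{u_0}+\norm{\bar X-u_0}^2\le-qs+q^2s^2(m+1)<0 .
\]
There are finitely many such samples, and $\mu\to u_0$ as $t\to0$. So for small $t$, $\inp{\bar X-\mu}{\bar X}<0$ on all of them. The integrand in \eqref{Eq:scalar-gain} is then never positive, and it is negative whenever $\hat\alpha>0$.\qed

\subsection{Proof of Corollary~\ref{Cor:threshold}}\label{Sec:proof-cor}
The lower bounds follow from Theorem~\ref{Th:negative}(i) and (ii). There is an absolute constant $c'$ such that $\log n_0(d)\le c'\theta^{-4}$ for all $d>2$. If $\theta:=(c'/\log n)^{1/4}\le1/4$, Theorem~\ref{Th:sharp} gives $d_n^*\le2/(1-2\theta)\le2+8\theta$. The remaining $n\ge3$ form a bounded set, and for them Theorem~\ref{Th:alln} gives $d_n^*\le c_1^2$.\qed

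\subsection{Proof of Theorem~\ref{Th:normal}}\label{Sec:proof-normal}
Let $d=d(\PP)$. The statistic $\hat\Delta$ is positive almost surely and independent of $\bar X$. Gaussian integration by parts in an eigenbasis of $\Sigma$, conditionally on $\hat\Delta$, gives
\[
\E\inp{\bar X-\mu}{\tilde\alpha\bar X}=\frac1n\,\E\left[\tilde\alpha\left(\Tr\Sigma-\frac{2\inp{\bar X}{\Sigma\bar X}}{\hat\Delta+\norm{\bar X}^2}\right)\right]\ge\left(1-\frac2d\right)\Delta\,\E\tilde\alpha .
\]
Moreover $\tilde\alpha^2\norm{\bar X}^2=\tilde\alpha(1-\tilde\alpha)\hat\Delta<\tilde\alpha\hat\Delta$ almost surely. The function $\varphi(t)=\E[(t+\norm{\bar X}^2)^{-1}]$ is decreasing, so $\hat\Delta$ and $\varphi(\hat\Delta)$ are negatively correlated under the size-biased law of $\hat\Delta$. Hence
\[
\E[\tilde\alpha\hat\Delta]=\E[\hat\Delta^2\varphi(\hat\Delta)]\le\frac{\E\hat\Delta^2}{\Delta}\,\E[\hat\Delta\varphi(\hat\Delta)]\le\left(1+\frac2{(n-1)d}\right)\Delta\,\E\tilde\alpha .
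\]
The last step uses $\operatorname{Var}\hat\Delta=2\Tr[\Sigma^2]/(n^2(n-1))$ and $\Tr[\Sigma^2]\le(\Tr\Sigma)^2/d$. Therefore
\[
\Delta-\E\norm{\hat\mu_{c\tilde\alpha}-\mu}^2>c\,\Delta\left[2-\frac4d-c-\frac{2c}{(n-1)d}\right]\E\tilde\alpha ,
\]
and the bracket is non-negative under the stated condition.\qed

\appendix
\section{Supplementary Results}
This appendix contains the three elementary lemmas used in Section~\ref{Sec:proofs}, in the notation of that section.

\begin{appxlem}\label{Lem:weight}
Let $T\ge0$ and $Q\ge\max\{T,\norm W^2\}$ be random variables. Suppose $e=\norm Z^2-T$ satisfies $\E e^2\le3\sigma^4$. Put $M=\E[T^2/Q]$ and
\[
\Psi=\frac{4T}{\sqrt{QD}}+\frac{4(|e|+\sigma^2)}{D}.
\]
Then the following hold:
\begin{itemize}
\item[(i)] $\norm\nu\le2\sqrt Q+\sqrt{|e|}$;
\item[(ii)] $\Psi\ge1$ on $\{Q<D/16\}$, and $T/Q\le\Psi$ everywhere;
\item[(iii)] $(\E\Psi^2)^{1/2}\le(4\sqrt M+11\sqrt\Gamma)/\sqrt D$.
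\end{itemize}
\end{appxlem}

\begin{proof}
Part (i) follows from $\norm\nu\le\norm W+\norm Z\le\sqrt Q+\sqrt{T+|e|}$. It implies $D\le8Q+2|e|+\sigma^2$. If $Q<D/16$, then $D\le4|e|+2\sigma^2$, so $\Psi\ge1\ge T/Q$. If $Q\ge D/16$, then $T/Q\le4T/\sqrt{QD}$. Part (iii) is Minkowski's inequality, with $4(\sqrt3+1)\le11$ and $\sigma^2/D=\sqrt{\Gamma/D}$.
\end{proof}

\begin{appxlem}\label{Lem:rearr}
For any $\rho_1,\ldots,\rho_n\ge0$, $\ \sum_i\rho_iF^{(i)}/R^{(i)}\le F$.
\end{appxlem}

\begin{proof}
If at most one $\rho_i$ is positive, the left side is $0$. Otherwise every $R^{(i)}$ is positive, and
\[
F-\sum_i\frac{\rho_iF^{(i)}}{R^{(i)}}=\sum_{i\ne j}\frac{\rho_i\rho_j(\rho_i-\rho_j)}{R^{(i)}}=\sum_{i<j}\frac{\rho_i\rho_j(\rho_i-\rho_j)^2}{R^{(i)}R^{(j)}}\ge0 .\qedhere
\]
\end{proof}

\begin{appxlem}\label{Lem:pairs}
In the setting of Section~\ref{Sec:proof-alln}, $\norm{Z-Y_{ij}}\le2\sqrt T$, $\E\Lambda=0$, and
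\[
\E e^2\le\frac{3\sigma^4}d,\qquad\E U_1\le\frac{3\sigma^4}d,\qquad\E U_2\le\frac{2\sigma^4}d,\qquad\E U_3\le\frac{3\sigma^2D}d .
\]
\end{appxlem}

\begin{proof}
We have $Z-Y_{ij}=\xi_i+\xi_j-\frac2{n-2}\sum_{l\ne i,j}\xi_l$. The coefficients sum to $0$, so each $\xi_l$ may be replaced by $\tilde X_l$. Their squares sum to $\frac{2n}{n-2}$. Hence $\norm{Z-Y_{ij}}^2\le\frac{2n}{n-2}\hat R=\frac{2(n-1)}{n-2}T\le4T$.

Next, $n^2\Tr[\Sigma^2]\le\sigma^4/d$ and $e=\frac n{n-1}\sum_{i\ne j}\inp{\xi_i}{\xi_j}$. So $\E e^2=\frac{2n}{n-1}n^2\Tr[\Sigma^2]\le3\sigma^4/d$. The vector $\zeta=\xi_i-\xi_j$ has covariance $2\Sigma$. The vector $Y_{ij}$ is centered, independent of $\zeta$, and has covariance $\frac{n^2}{n-2}\Sigma$. Since $w_{ij}\norm{\Pi_{ij}y}^2=\inp\zeta y^2/(n-1)$ for every $y$,
\[
\E U_1=\frac n{n-2}\,n^2\Tr[\Sigma^2]\le\frac{3\sigma^4}d,\qquad\E U_3=n\inp\nu{\Sigma\nu}+\E U_1\le\frac{3\sigma^2D}d .
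\]

Finally, let $Z'=\sum_{l\ne i,j}\xi_l$. Then $\Pi_{ij}^\perp Z=\Pi_{ij}^\perp Z'+2\Pi_{ij}^\perp\xi_i$, and
\begin{equation}\label{Eq:foot}
\norm\zeta^2\,\Pi_{ij}^\perp\xi_i=\inp{\xi_i}\zeta\xi_j-\inp{\xi_j}\zeta\xi_i=\rho_i\xi_j+\rho_j\xi_i-\inp{\xi_i}{\xi_j}(\xi_i+\xi_j).
\end{equation}
Each term on the right is integrable and has mean $0$, by independence. The same is true of $\norm\zeta^2\Pi_{ij}^\perp Z'$. Hence $\E\Lambda=0$. The middle expression in \eqref{Eq:foot} also gives
\[
\norm\zeta\,|\inp{\Pi_{ij}^\perp\xi_i}a|\le\norm{\inp{\xi_j}a\xi_i-\inp{\xi_i}a\xi_j},
\]
and the right side has second moment at most $2\norm\Sigma\Tr\Sigma$. Since $Z'$ is centered and independent of $(\xi_i,\xi_j)$,
\[
\E\left[\norm\zeta^2\inp Z{\Pi_{ij}^\perp a}^2\right]\le\big(2(n-2)+8\big)\norm\Sigma\Tr\Sigma .
\]
Summing over pairs gives $\E U_2\le n(n+2)\norm\Sigma\Tr\Sigma\le2\sigma^4/d$.
\end{proof}

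\end{document}
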